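\documentclass{amsart}
\title{Normal ideals with prescribed quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\p}{\mathcal{P}}
\DeclareMathOperator{\add}{Add}
\DeclareMathOperator{\col}{Col}

\begin{document}

\begin{abstract}
Assuming an almost-huge cardinal with a weakly compact target, we build a model in which every complete boolean algebra of size at most $2^{\omega_1}$ that collapses $\omega_1$ is the quotient of $\p(\omega_1)$ by a normal ideal. Thus a universality axiom that Woodin refuted for ideals on $[\omega_2]^{\omega_1}$ is consistent for ideals on $\omega_1$. From a huge cardinal we get the corresponding statement for $\p_{\omega_1}(\lambda)$, for all regular uncountable $\lambda$ at once.
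\end{abstract}

\maketitle

Forcing with the quotient $\p(Z)/I$ by a countably complete ideal produces a generic elementary embedding, and what one can do with the embedding depends on which boolean algebra the quotient is. In 1949 Sikorski asked whether such a quotient can be complete (see \cite{ks}). Since Kunen's construction of a saturated ideal \cite{kunen}, several kinds of complete quotients of $\p(\omega_1)$ have been shown consistent. They include layered algebras \cite{fms}, the completions of $\col(\omega,{<}\omega_2)$ \cite{shelah} and of $\col(\omega,\omega_1)$ (Woodin, see \cite{foreman}), algebras with antichains of size $\omega_2$ \cite{ks}, and rigid algebras \cite{ce}. Eskew \cite{eskew} obtained $\lambda$-dense ideals on $\p_{\omega_1}(\lambda)$ for all regular uncountable $\lambda$. More recently, Eskew and Hayut \cite{eh} realized $\col(\mu,\mu^+)$ for all regular $\mu$, and Mohammadpour and Sargsyan \cite{ms} realized $\col(\omega,\lambda)$ for all regular uncountable $\lambda$, from less than a Woodin limit of Woodin cardinals. Each of these constructions is designed around the algebras it is meant to produce.

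Foreman \cite{foreman} discusses an axiom that would supply all the plausible algebras together: every $\omega_2$-c.c.\ algebra of size at most $2^{\omega_2}$ that collapses $\omega_1$ is the quotient by a normal fine ideal on $[\omega_2]^{\omega_1}$. This is false, since Woodin showed that the instances $\col(\omega,\omega_1)$ and $\col(\omega,{<}\omega_2)$ contradict each other. Eskew \cite{rims,axioms} found many more pairs of incompatible ideals. These arguments need an ultrapower that is closed under sequences as long as the image of the critical point, and so they leave open the basic case of ideals on $\omega_1$. Can every $\omega_2$-c.c.\ complete algebra of size at most $2^{\omega_1}$ that collapses $\omega_1$ be a normal quotient of $\p(\omega_1)$?

We show that the answer is yes. In fact we give models of CH, with a wide range of values for $2^{\omega_1}$, in which the complete quotients of $\p(\omega_1)$ by countably complete ideals are exactly the algebras that pass two elementary tests (Theorem~\ref{local}). We then give a model of GCH with a similar classification for every $\p_{\omega_1}(\lambda)$ with $\lambda$ regular, where many algebras without the chain condition are realized as well (Theorem~\ref{global}). In the last section we prove that the universality axiom implies $2^{\omega_1}=\omega_2$, and that its analogue at $\mu^+$ is false when $\mu=\mu^{<\mu}$ is uncountable, even for $\mu$-closed forcing.

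The main tool is the anonymous collapse of \cite{eskew}, which retains the reals of a Levy collapse but not the way they were added. There it is used to lift an almost-huge embedding with as little forcing as possible. We use it to lift the embedding inside an extension by an arbitrary given algebra, and we write the generic filter for that algebra into the lifted embedding.

\section{Preliminaries}

\subsection{Forcing}
Our general references are \cite{jech} and \cite{cummings}. The boolean completion of a poset $\mathbb P$ is $\mathcal B(\mathbb P)$. A poset is \emph{$\mu$-closed} if its descending sequences of length less than $\mu$ have lower bounds. It \emph{makes $\lambda$ countable} if every condition forces that $\lambda$ is countable.

\begin{lemma}\label{basic}
Let $\beta$ be an infinite cardinal.
\begin{enumerate}[(1)]
\item A complete boolean algebra of size at most $\beta$ is $\beta$-c.c.
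\item If $|\mathbb Q|\leq\beta$, then $\mathcal B(\mathbb Q\times\col(\omega,\beta))\cong\mathcal B(\col(\omega,\beta))$.
\item If $\lambda$ is regular, $\mathbb Q$ is $\lambda$-closed, $|\mathbb Q|\leq\beta$ and $q\in\mathbb Q$, then $\col(\lambda,\beta)$ adds a generic filter for $\mathbb Q$ containing $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the subsets of an antichain of size $\beta$ have $2^\beta$ different joins. For (2), see \cite[Lemma 26.7]{jech}. For (3), view the generic object as a function $f:\lambda\to\mathbb Q$. Put $q_0=q$, and let $q_{\alpha+1}$ be $f(\alpha)$ if $f(\alpha)\leq q_\alpha$, and $q_\alpha$ otherwise. At limits take a lower bound, using a choice function from the ground model. By density, the sequence enters every dense subset of $\mathbb Q$ from the ground model.
\end{proof}

For regular cardinals $\nu\leq\lambda$, let
\[ \mathbb L(\nu,\lambda,\delta)=\col(\lambda,{<}\delta)\times\add(\nu,\delta). \]
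The first factor consists of the partial functions $p$ on $[2,\delta)\times\lambda$ of size less than $\lambda$ with $p(\xi,\alpha)<\xi$. The second consists of the partial functions from $\delta\times\nu$ to $2$ of size less than $\nu$. We regard a condition as a single function on the disjoint union of these two sets of coordinates. For any function $p$ on such coordinates, $p\restriction\gamma$ is its restriction to the coordinates $(\xi,\alpha)$ with $\xi<\gamma$. If $\delta>\lambda$ is inaccessible, then $\mathbb L(\nu,\lambda,\delta)$ is $\nu$-closed and $\delta$-c.c., has size $\delta$, and adds a map from $\lambda$ onto each nonzero ordinal below $\delta$.

Suppose $\mathbb D$ is a complete boolean algebra and $\dot X$ is a name for a function from an ordinal $\eta$ to $2$. Let $\mathbb D_{\dot X}$ be the complete subalgebra generated by the values $\|\dot X(\alpha)=1\|$. For each element of $\mathbb D_{\dot X}$, fix an infinitary boolean expression for it in these generators. Given $Y:\eta\to 2$ in an outer model, let $F_Y$ be the set of elements whose expression comes out true when the $\alpha$-th generator is assigned the truth value $Y(\alpha)$. We call $Y$ \emph{generic for $\mathbb D_{\dot X}$} if $F_Y$ is a generic filter that interprets $\dot X$ as $Y$. This property is absolute between transitive models of ZF that contain $Y$ and a large enough rank-initial segment of the ground model.

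If $G\subseteq\mathbb D$ is generic and $X=\dot X^G$, then $F_X=G\cap\mathbb D_{\dot X}$ and $V[X]=V[F_X]$; see \cite[Lemma 15.40]{jech}. Conversely, if $Y$ is generic for $\mathbb D_{\dot X}$, then forcing with the quotient $\mathbb D/F_Y$ gives a generic $G\subseteq\mathbb D$ with $\dot X^G=Y$.

\subsection{Ideals}
Ideals are proper and contain all singletons. An ideal $I$ on $Z\subseteq\p(\lambda)$ is \emph{fine} if $\{z:\alpha\notin z\}\in I$ for each $\alpha<\lambda$. It is \emph{normal} if every choice function on a set outside $I$ is constant on a set outside $I$. Ideals on a cardinal $\kappa$ are the case $Z=\lambda=\kappa$, and there we take normality to include $\kappa$-completeness. We need one standard fact from \cite{foreman}.

\begin{lemma}\label{sat}
Suppose $\kappa=\mu^+\leq\lambda$, $I$ is a normal, fine, $\kappa$-complete ideal on $Z\subseteq\p_\kappa(\lambda)$, and $\p(Z)/I$ is $\lambda^+$-c.c. If $G\subseteq\p(Z)/I$ is generic, then $V^Z/G$ is isomorphic to a transitive class closed under $\lambda$-sequences in $V[G]$, the ultrapower map has critical point $\kappa$, and $|\lambda|=\mu$ in $V[G]$.
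\end{lemma}

\subsection{Elementary embeddings}
We use Silver's criterion without comment: if $j:V\to M$ is elementary, $G\subseteq\mathbb P$ is generic over $V$, $G'\subseteq j(\mathbb P)$ is generic over $M$, and $j[G]\subseteq G'$, then $j$ lifts to an elementary map from $V[G]$ to $M[G']$ sending $G$ to $G'$.

Call $\delta$ a \emph{target} of $\kappa$ if some elementary $j:V\to M$ with critical point $\kappa$ has $j(\kappa)=\delta$ and $M^{<\delta}\subseteq M$. So $\kappa$ is almost-huge when it has a target. The following can be found in \cite[Section 2]{eskew}; see also \cite[24.11]{kanamori}.

\begin{lemma}\label{target}
\begin{enumerate}[(1)]
\item If $\delta$ is a target of $\kappa$, then $\delta$ is inaccessible, and $\kappa$ is $\alpha$-supercompact for all $\alpha<\delta$. There is a witnessing embedding $j$, defined from a sequence of ultrafilters on the sets $\p_\kappa(\alpha)$ for $\kappa\leq\alpha<\delta$, such that $j(\delta)<\delta^+$ and $j[\delta]$ is cofinal in $j(\delta)$.
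\item Every huge cardinal has an unbounded subset $S$ such that $\beta$ is a target of $\alpha$ whenever $\alpha<\beta$ are in $S$.
\end{enumerate}
\end{lemma}

\section{Prescribed quotients from large cardinals}

In this section we prove that the following statement is consistent with CH and $2^{\omega_1}=\omega_2$.

\begin{definition}
\emph{Universality} is the assertion that every $\omega_2$-c.c.\ complete boolean algebra of size at most $2^{\omega_1}$ that makes $\omega_1$ countable is isomorphic to $\p(\omega_1)/I$ for some normal ideal $I$.
\end{definition}

We first describe a class of forcing extensions that is defined only in terms of their countable sequences. We then show that an almost-huge embedding can be lifted inside any extension in this class, with enough freedom left over to encode a given subset of the target.

\subsection{Solovay extensions}

\begin{definition}
Let $\delta$ be inaccessible in $V$. A set-forcing extension $U$ of $V$ is a \emph{$\delta$-Solovay extension} if:
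\begin{enumerate}[(1)]
\item $\omega_1=2^\omega=\delta$ in $U$, and
\item every $\omega$-sequence of ordinals in $U$ lies in $V[h]$ for some $h\in U$ that is generic over $V$ for a poset in $V_\delta$.
\end{enumerate}
\end{definition}

The next two lemmas are known. The first is due to Kunen (see \cite{hs}), and its relevance to the anonymous collapse is pointed out in \cite{eskew}. The second is due to Woodin (see \cite{bb}), and \cite{eskew} has a version for higher cardinals.

\begin{lemma}\label{wc}
Suppose $\delta$ is weakly compact, $\mathbb T$ is a $\delta$-c.c.\ poset of size at most $\delta$, $G\subseteq\mathbb T$ is generic, and $\delta=\omega_1$ in $V[G]$. Then $V[G]$ is a $\delta$-Solovay extension.
\end{lemma}

\begin{proof}
We may assume that the conditions of $\mathbb T$ are ordinals below $\delta$. Let $\dot s$ name an $\omega$-sequence of ordinals, and for each $n$ pick a maximal antichain deciding $\dot s(n)$. These antichains are all contained in some $\beta<\delta$.

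The chain condition says that every antichain is an element of $V_\delta$, and this is a $\Pi^1_1$ statement about $(V_\delta,\in,\mathbb T)$. So it also holds in some elementary substructure $(V_\gamma,\in,\mathbb T\cap\gamma)$ with $\beta<\gamma<\delta$. A maximal antichain of $\mathbb T\cap\gamma$ is then an element of $V_\gamma$, and by elementarity it is maximal in $\mathbb T$. Hence $G\cap\gamma$ is generic over $V$, and $\dot s^G\in V[G\cap\gamma]$. Every real has a name in $V_\delta$, so $2^\omega=\delta$ in $V[G]$.
\end{proof}

\begin{lemma}\label{levy}
Suppose $U$ is a $\delta$-Solovay extension, $\kappa<\delta$, and $K_0\in U$ is generic over $V$ for $\col(\omega,{<}\kappa)$. Then some forcing of size at most $\delta$ over $U$ adds a filter $K\supseteq K_0$ on $\col(\omega,{<}\delta)$, generic over $V$, such that $V[K]$ and $U$ have the same reals.
\end{lemma}

\begin{proof}
The conditions are the filters $k\supseteq K_0$ in $U$ that are generic over $V$ for $\col(\omega,{<}\alpha)$ for some $\alpha\in[\kappa,\delta)$. They are ordered by reverse inclusion. Each is hereditarily countable in $U$, so there are at most $\delta$ of them.

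Let $k\subseteq\col(\omega,{<}\alpha)$ be a condition and let $r\in U$ be a real. The pair $(k,r)$ is coded by a real, so it lies in some $V[h]$ as in the definition. By the intermediate model theorem, $V[h]$ is a generic extension of $V[k]$ by a poset $\mathbb Q$ of size less than $\delta$. Let $\beta<\delta$ be any cardinal of $V[k]$ above $\alpha$ and $|\mathbb Q|$. Since $\delta$ is inaccessible in $V[h]$, there is $g\in U$ that is generic over $V[h]$ for $\col(\omega,\beta)$. By Lemma~\ref{basic}(2), $\mathbb Q\times\col(\omega,\beta)$ and $\col(\omega,[\alpha,\beta])$ have isomorphic completions in $V[k]$. So there is a condition $k'\supseteq k$ on $\col(\omega,{<}\beta+1)$ with $r\in V[h][g]=V[k']$.

Let $K$ be the union of a generic set of conditions. We have shown that its initial segments are generic over $V$, reach arbitrarily high below $\delta$, and capture all reals of $U$. As $\col(\omega,{<}\delta)$ is $\delta$-c.c., $K$ is generic over $V$, and each real of $V[K]$ is added by an initial segment and so belongs to $U$.
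\end{proof}

\subsubsection{Lifting through the anonymous collapse}

Let $\eta$ be inaccessible, and let $\add(\eta)$ be the tree $2^{<\eta}$. Put
\[ B(\eta)=\mathcal B(\col(\omega,{<}\eta)*\dot{\add}(\eta)), \]
and let $\dot X$ name the function from $\eta$ to $2$ added by the second step. The \emph{anonymous collapse} of \cite{eskew} is the subalgebra $A(\eta)=B(\eta)_{\dot X}$.

If $K*X$ is generic, then every real of $V[K]$ occurs as a block of consecutive values of $X$. Therefore $\omega_1=2^\omega=\eta$ in $V[X]$. Since $B(\eta)$ has a dense subset of size $\eta$, cardinals and cofinalities above $\eta$ are preserved, and $|A(\eta)|\leq 2^\eta$.

From now until Section~\ref{globalsec}, $\delta$ is a target of $\kappa$ and $j:V\to M$ is as in Lemma~\ref{target}(1). The following lemma isolates the central step in the construction of dense ideals in \cite{eskew}. What matters for us is that it needs no information about the forcing that produced $U$.

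\begin{lemma}\label{anon}
Suppose $U$ is a $\delta$-Solovay extension and $X\in U$ is generic over $V$ for $A(\kappa)$. Then there is $\hat X\in U$, generic over $M$ for $j(A(\kappa))$, such that $j$ lifts to a map from $V[X]$ to $M[\hat X]$, and $M[\hat X]$ contains every $\omega$-sequence of ordinals in $U$.
\end{lemma}

\begin{proof}
The quotient $B(\kappa)/F_X$ has fewer than $\delta$ dense subsets in $V[X]$, so $U$ contains a filter meeting them all. This gives $K_0\in U$ such that $K_0*X$ is generic over $V$ for $B(\kappa)$. Let $K\supseteq K_0$ come from Lemma~\ref{levy}, in a $\delta^+$-c.c.\ extension $U'$ of $U$. Let $T=(2^{<\delta})^U$. Since $V_\delta\subseteq M$, the models $M[K]$, $V[K]$ and $U$ have the same reals. Hence $T=\add(\delta)^{M[K]}$.

In $M[K_0]$, let $\mathbb D=\mathcal B(\col(\omega,[\kappa,\delta))*\dot{\add}(\delta))$, and let $\mathbb D_{\dot X}$ be the subalgebra generated by the second step. Let $a$ be a rank-initial segment of $M[K_0]$ that is large enough to determine genericity for $\mathbb D_{\dot X}$ over $M[K_0]$. Let $R=L(a,T)$ be the least inner model of ZF with $a$ and $T$ as elements. It is contained in both $U$ and $M[K]$.

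Because $j(\delta)$ is inaccessible in $M[K]$, the set $\p(T)\cap R$ has size less than $j(\delta)$ there. So it has size at most $|\delta|$ in $U'$, and by the chain condition it has size at most $\delta$ in $U$. In $U$, the tree $T$ is countably closed, $\delta=\omega_1$, and $X\in T$. We can therefore build in $U$ a branch $\hat X\supseteq X$ that is generic for $T$ over $R$.

We claim that $\hat X$ is generic for $\mathbb D_{\dot X}$ over $M[K_0]$. Otherwise, by absoluteness, some $t\subseteq\hat X$ forces over $R$ that the generic branch lacks this property. Take a branch $Y\supseteq t$ that is generic for $T$ over $M[K]$. Then $Y$ is generic over $R$. But $Y$ is the second step of a generic for $\mathbb D$ over $M[K_0]$, so it does have the property. This contradiction proves the claim.

By the claim, a further extension has a filter $K'\supseteq K_0$ such that $K'*\hat X$ is generic over $M$ for $j(B(\kappa))$. Since $j$ fixes each condition in $\col(\omega,{<}\kappa)$, it lifts to a map from $V[K_0]$ to $M[K']$. This map fixes each condition in $\add(\kappa)$, and $X\subseteq\hat X$, so it lifts again, sending $X$ to $\hat X$. By elementarity $F_X$ is sent to the generic filter $F_{\hat X}$ on $j(A(\kappa))$. Thus $j[F_X]\subseteq F_{\hat X}$. Both filters are in $U$, so the lift from $V[X]$ to $M[\hat X]$ can be formed in $U$.

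By genericity over $R$, every real of $U$ occurs as a block of $\hat X$. So $M[\hat X]$ contains all hereditarily countable sets of $U$. If $s\in U$ is an $\omega$-sequence of ordinals, then $s=\tau^h$, where $h\in U$ is generic for a poset in $V_\delta$, and the name $\tau\in V$ is a subset of $M$ of size less than $\delta$. Then $\tau\in M$ and $h\in M[\hat X]$, so $s\in M[\hat X]$.
\end{proof}

\subsection{Construction of the ideals}\label{setup}

We work with the following objects.
\begin{itemize}
\item $X$ is generic over $V$ for $A(\kappa)$.
\item $\mathbb S$ is a countably closed poset in $V[X]$ of size less than $\delta$, $H_0\subseteq\mathbb S$ is generic, and $W_0=V[X][H_0]$.
\item $\nu\leq\lambda<\delta$ are uncountable regular cardinals of $W_0$.
\item $H$ is generic over $W_0$ for $\mathbb L=\mathbb L(\nu,\lambda,\delta)^{W_0}$, and $W=W_0[H]$.
\item For $\xi<\delta$, $A_\xi$ is the set of $\alpha<\nu$ such that $H$ gives the value $1$ to the coordinate $(\xi,\alpha)$ of $\add(\nu,\delta)$.
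\end{itemize}

The proof of the next theorem uses Magidor's method of partial master conditions (see \cite{foreman}), as the construction in \cite{eskew} does. In addition we set one value of each $\hat j(A_\xi)$ by hand, a device familiar from Woodin's alteration of Cohen generics (see \cite{cummings}).

\begin{theorem}\label{lift}
Let $U\supseteq W$ be a $\delta$-Solovay extension of $V$, and let $D\in U$ be any subset of $\delta$. Then in $U$, $j$ lifts to an elementary embedding $\hat j:W\to N$, where $N$ is closed under $\omega$-sequences in $U$, and
\[ D=\{\xi<\delta:\sup j[\nu]\in\hat j(A_\xi)\}. \]
\end{theorem}

\begin{proof}
Work in $U$, where every ordinal below $\delta$ is countable and $|j(\delta)|=\omega_1$. Let $\hat j:V[X]\to M[\hat X]$ be given by Lemma~\ref{anon}. Any inner model of ZFC that includes $M[\hat X]$ is closed under $\omega$-sequences, since it has all $\omega$-sequences of ordinals.

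In particular, $\hat j(\mathbb S)$ is countably closed in $U$. The countable directed set $\hat j[H_0]$ therefore has a lower bound. In $M[\hat X]$ there are fewer than $j(\delta)$ dense subsets of $\hat j(\mathbb S)$, so below this bound we can build a filter $\hat H_0$ that is generic over $M[\hat X]$. This lifts the embedding to $\hat j:W_0\to N_0=M[\hat X][\hat H_0]$.

Let $\rho=\sup j[\nu]$. Then $\rho<j(\nu)$, because in $N_0$ the set $j[\nu]$ is countable and $j(\nu)$ is an uncountable regular cardinal. If $p\in H$, there is $\beta<\nu$ such that every coordinate $(\xi,\alpha)$ of $\add(\nu,\delta)$ used by $p$ has $\alpha<\beta$. Since $j(\beta)<\rho$, the second factor of $\hat j(p)$ uses no coordinate of the form $(\zeta,\rho)$. So we may define a function $m$ by starting with $\bigcup\hat j[H]$ and adding, in the second factor, the values
\[ m(j(\xi),\rho)=\begin{cases}1&\text{if }\xi\in D,\\ 0&\text{if }\xi\in\delta\setminus D.\end{cases} \]

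For $\gamma<\delta$ let $\mathbb L_\gamma=\{p\restriction\gamma:p\in\mathbb L\}$. This set has size less than $\delta$ in $W_0$, so it is countable in $U$. The function $m\restriction j(\gamma)$ is the union of $\hat j[H\cap\mathbb L_\gamma]$ together with the countably many added values for $\xi<\gamma$. By the closure of $N_0$, it is a condition in $\hat j(\mathbb L_\gamma)$.

Let $\mathbb M$ be the set of $q\in\hat j(\mathbb L)$ such that $q\cup m$ is a function. The union of a descending $\omega$-sequence from $\mathbb M$ is again in $\mathbb M$. Suppose $q\in\mathbb M$ and $E\in N_0$ is a maximal antichain of $\hat j(\mathbb L)$. Since $\hat j(\mathbb L)$ is $j(\delta)$-c.c.\ in $N_0$ and $j[\delta]$ is cofinal in $j(\delta)$, there is $\gamma<\delta$ with $E\cup\{q\}\subseteq\hat j(\mathbb L_\gamma)$. The condition $q\cup(m\restriction j(\gamma))$ is compatible with some $e\in E$. Put
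\[ q'=q\cup(m\restriction j(\gamma))\cup e. \]
Then $q'$ lies in $\hat j(\mathbb L_\gamma)$ and extends $m\restriction j(\gamma)$, so $q'\in\mathbb M$.

There are $j(\delta)$ maximal antichains of $\hat j(\mathbb L)$ in $N_0$. We can thus build a descending $\omega_1$-sequence in $\mathbb M$ that passes below a member of each of them. It generates a filter $\hat H$ that is generic over $N_0$. Each $m\restriction j(\gamma)$ is compatible with every member of $\hat H$, and so belongs to $\hat H$ by genericity. In particular $\hat j[H]\subseteq\hat H$, and we get $\hat j:W\to N=N_0[\hat H]$. Finally, $\rho\in\hat j(A_\xi)$ iff $\hat H$ gives the value $1$ to $(j(\xi),\rho)$, and this happens iff $\xi\in D$.
\end{proof}

\begin{corollary}\label{ideal}
Let $W'$ be $W$, or a forcing extension of $W$ with no new sequences of ordinals of length less than $\delta$. Suppose that in $W'$, $\mathbb B$ is a complete boolean algebra with a dense subset of size at most $\delta$, and $\mathbb B$ forces that the extension is a $\delta$-Solovay extension of $V$.

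Then in $W'$ there is a normal, fine, countably complete ideal $I$ on $Z=\p_{\omega_1}(\nu)$ such that $\p(Z)/I$ is isomorphic to a dense subalgebra of $\mathbb B$. If $|\mathbb B|\leq\delta$, then we can have $\p(Z)/I\cong\mathbb B$. If $\nu=\kappa$, then $Z$ can be replaced by $\omega_1$.
\end{corollary}

\begin{proof}
In $W'$, let $\langle b_\xi:\xi<\delta\rangle$ list a dense subset of $\mathbb B$, and let it list all of $\mathbb B$ if $|\mathbb B|\leq\delta$. For any generic $G\subseteq\mathbb B$, Theorem~\ref{lift} applies to $U=W'[G]$ and $D=\{\xi:b_\xi\in G\}$. Fix $\mathbb B$-names for the resulting objects $\hat X$, $\hat H_0$ and $\hat H$. Together with $j$, these determine $\hat j$.

Since $\mathbb L$ is countably closed, $Z$ is the same in $W_0$, $W$ and $W'$, and it has size less than $\delta$. So all subsets of $Z$, all $\omega$-sequences of such subsets, and all functions from $Z$ to $\nu$ that lie in $W'$ already lie in $W$. By the closure of $N$, it is forced that $j[\nu]\in\hat j(Z)$. Hence in $W'$,
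\[ h(A)=\|\,j[\nu]\in\hat j(A)\,\| \]
defines a boolean homomorphism from $\p(Z)$ to $\mathbb B$. Let $I$ be its kernel.

The ideal $I$ is countably complete because $\hat j$ commutes with countable unions. It is fine because $j(\alpha)\in j[\nu]$ for $\alpha<\nu$. For normality, let $f$ be a choice function on a set $A\notin I$. There are $\alpha<\nu$ and a nonzero $b\leq h(A)$ forcing $\hat j(f)(j[\nu])=j(\alpha)$. Then $b\leq h(f^{-1}[\{\alpha\}])$, so $f$ is constant on a set outside $I$.

For each $\xi<\delta$,
\[ h(\{z\in Z:\sup z\in A_\xi\})=\|\sup j[\nu]\in\hat j(A_\xi)\|=\|\check b_\xi\in\dot G\|=b_\xi. \]
So $\p(Z)/I$ is isomorphic to a subalgebra of $\mathbb B$ that contains every $b_\xi$.

If $\nu=\kappa$, then $j[\nu]$ is the ordinal $\kappa$. So $h$ takes the value $1$ on the set of countable ordinals, and we may restrict it to subsets of that set without changing its range.
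\end{proof}

\subsubsection{Ideals on $\omega_1$}

\begin{theorem}\label{local}
Suppose $\kappa$ has a weakly compact target $\delta$, and $\lambda$ is regular with $\kappa\leq\lambda<\delta$. There is a forcing extension, preserving the cardinals in $[\kappa,\lambda]$, in which $2^\omega=\omega_1=\kappa$, $2^{\omega_1}=\lambda^+$, and the following are equivalent for every complete boolean algebra $\mathbb B$:
\begin{enumerate}[(1)]
\item $\mathbb B\cong\p(\omega_1)/I$ for some normal ideal $I$.
\item $\mathbb B\cong\p(\omega_1)/I$ for some countably complete ideal $I$.
\item $|\mathbb B|\leq 2^{\omega_1}$, and $\mathbb B$ makes $\lambda$ countable.
\end{enumerate}
In particular, for $\lambda=\kappa$ the extension satisfies Universality.
\end{theorem}

\begin{proof}
Form $W$ with $\mathbb S$ trivial and $\nu=\kappa$. As $\mathbb L$ is countably closed, $2^\omega=\omega_1=\kappa$ in $W$. The factor $\col(\lambda,{<}\delta)$ preserves the cardinals up to $\lambda$ and makes $\delta=\lambda^+$. After it, $\add(\kappa,\delta)$ is countably closed and, by CH, $\omega_2$-c.c. So no further cardinals are collapsed, and counting names gives $2^{\omega_1}=\delta$.

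Clearly (1) implies (2). That (2) implies (3) is a consequence of CH; see Proposition~\ref{necessary} below.

Assume (3), and let $G\subseteq\mathbb B$ be generic over $W$. By Lemma~\ref{basic}(1), $\mathbb B$ is $\delta$-c.c., so $\delta=\omega_1$ in $W[G]$. Take a name $\dot{\mathbb B}$ for a copy of $\mathbb B\setminus\{0\}$, such that $\dot{\mathbb B}$ is forced to be a $\delta$-c.c.\ poset on a subset of $\delta$. In $V$, the iteration $A(\kappa)*\dot{\mathbb L}*\dot{\mathbb B}$ is $\delta$-c.c.\ and has a dense subset of size at most $\delta$. By Lemma~\ref{wc}, $W[G]$ is a $\delta$-Solovay extension of $V$. Corollary~\ref{ideal}, with $W'=W$, gives (1).
\end{proof}

When $\lambda=\kappa$ we have $\omega_2^{\omega_1}=\omega_2$, so the theorem applies to the completion of every $\omega_2$-c.c.\ poset of size at most $\omega_2$ that makes $\omega_1$ countable. Both members of Woodin's incompatible pair are among these. So is $\col(\omega,\omega_1)*\dot{\mathbb Q}$ whenever $\dot{\mathbb Q}$ is forced to be c.c.c.\ and of size at most the continuum.

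\subsubsection{All regular cardinals at once}\label{globalsec}

To treat every $\lambda$ we iterate the posets $\mathbb L$. The later stages preserve the ideals found at earlier stages, but they also add new algebras of size $\lambda^+$, and Lemma~\ref{wc} says nothing about these. We deal with them by using supercompact targets. The argument follows the pattern of proofs of generic absoluteness for proper forcing, such as Schindler's \cite{schindler}, and it lets us weaken the chain condition.

\begin{definition}
Let $\delta$ be regular and uncountable, and let $\mathbb Q$ be a poset of size at most $\delta$, which we take to be a poset on a subset of $\delta$. We call $\mathbb Q$ \emph{$\delta$-proper} if $(H_{\delta^+},\in,\mathbb Q)$ has an expansion $\mathfrak A$ in a countable language with the following property. Whenever $Y\prec\mathfrak A$, $|Y|<\delta$ and $Y\cap\delta\in\delta$, each $q\in\mathbb Q\cap Y$ has an extension forcing that $\dot G\cap Y$ meets every dense subset of $\mathbb Q$ in $Y$.
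\end{definition}

If $\mathbb Q$ is $\delta$-c.c., then it is $\delta$-proper, because every antichain in such a $Y$ is a subset of $Y$.

\begin{lemma}\label{sc}
In the setting of Section~\ref{setup}, suppose that $\nu=\lambda$ and that $\delta$ is supercompact in $V$. Let $W'$ be an extension of $W$ by a $\delta$-directed-closed poset $\mathbb R$. Suppose that in $W'$, $\mathbb Q$ has size at most $\delta$, is $\delta$-proper, and makes $\lambda$ countable. Then every generic extension of $W'$ by $\mathbb Q$ is a $\delta$-Solovay extension of $V$.
\end{lemma}

\begin{proof}
We give a density argument over $W$. Suppose $r\in\mathbb R$ forces that $\dot{\mathbb Q}$ is as above with witness $\dot{\mathfrak A}$, that $\dot q\in\dot{\mathbb Q}$, and that $\dot s$ is a $\dot{\mathbb Q}$-name for an $\omega$-sequence of ordinals.

Since $W_0$ comes from a forcing of size less than $\delta$, the cardinal $\delta$ is supercompact in $W_0$. Let $\chi$ be a large regular cardinal. By Magidor's characterization of supercompactness \cite{magidor}, in $W_0$ there are regular cardinals $\lambda<\gamma<\bar\chi<\delta$ and an elementary $\pi:H_{\bar\chi}\to H_\chi$ with critical point $\gamma$, such that $\pi(\gamma)=\delta$ and the range of $\pi$ contains $\mathbb L$-names for $\mathbb R$, $r$, $\dot{\mathbb Q}$, $\dot{\mathfrak A}$, $\dot q$ and $\dot s$.

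The preimage of $\mathbb L$ is $\mathbb L_\gamma$, which $\pi$ fixes pointwise. Let $W_1=W_0[H\cap\mathbb L_\gamma]$, and lift $\pi$ in $W$ to a map from $H_{\bar\chi}^{W_1}$ to $H_\chi^W$. Let $\bar{\mathbb R}$ and $\bar r$ be the preimages of $\mathbb R$ and $r$. In $W_1$, the poset $\bar{\mathbb R}$ is $\lambda$-closed and has size less than $\delta$. For each $\beta\in[\gamma,\delta)$, the model $W$ contains a generic for $\col(\lambda,\beta)$ over $W_1$. By Lemma~\ref{basic}(3), it therefore contains a filter $\bar t\subseteq\bar{\mathbb R}$, generic over $W_1$, with $\bar r\in\bar t$. The set $\pi[\bar t]$ is directed and of size less than $\delta$, so it has a lower bound $r^*\leq r$.

Let $t\subseteq\mathbb R$ be generic with $r^*\in t$. Then $\pi$ lifts to a map from $H_{\bar\chi}^{W_1[\bar t]}$ to $H_\chi^{W[t]}$. Write $\mathbb Q$, $\mathfrak A$, $q$ and $\sigma$ for the interpretations by $t$ of $\dot{\mathbb Q}$, $\dot{\mathfrak A}$, $\dot q$ and $\dot s$, and let $\bar\sigma=\pi^{-1}(\sigma)$. The set $Y=\ran(\pi)\cap H_{\delta^+}^{W[t]}$ is elementary in $\mathfrak A$, has size less than $\delta$, and satisfies $Y\cap\delta=\gamma$. Take $q^*\leq q$ as in the definition of $\delta$-properness, and let $G\subseteq\mathbb Q$ be generic with $q^*\in G$.

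The preimage of $\mathbb Q$ is $\mathbb Q\cap\gamma$. Every dense subset $E$ of this poset in $W_1[\bar t]$ is in the domain of $\pi$, and $\pi(E)\cap Y=E$. So $G\cap\gamma$ is generic over $W_1[\bar t]$, and $\sigma^G=\pi\circ\bar\sigma^{G\cap\gamma}$. Since $\pi\restriction\bar\chi\in W_0$, we conclude that
\[ \sigma^G\in W_1[\bar t][G\cap\gamma]. \]
This model is an extension of $V$ by a forcing of size less than $\delta$.

By density, clause (2) in the definition of a Solovay extension holds in every extension of $W'$ by $\mathbb Q$. It follows that $\delta$ remains uncountable, and so $\delta=\omega_1$ there. The argument also shows that each real has the form $\bar\sigma^{G\cap\gamma}$ with $\bar\sigma\in H_\delta^W$ and $\gamma<\delta$. Hence $2^\omega=\delta$.
\end{proof}

\begin{theorem}\label{global}
If ZFC is consistent with a huge cardinal, then it is consistent that GCH holds and the following are true for every regular uncountable $\lambda$:
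\begin{enumerate}[(1)]
\item A complete boolean algebra $\mathbb B$ is isomorphic to $\p(\p_{\omega_1}(\lambda))/I$ for some normal, fine, countably complete ideal $I$ if and only if $|\mathbb B|\leq\lambda^+$ and $\mathbb B$ makes $\lambda$ countable.
\item Every $\lambda^+$-proper poset of size at most $\lambda^+$ that makes $\lambda$ countable has the same completion as $\p(\p_{\omega_1}(\lambda))/I$ for some such ideal $I$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ be as in Lemma~\ref{target}(2), let $\kappa=\min S$, and let $\theta$ be the least inaccessible limit point of $S$. In $V_\theta$, every member of $S\cap(\kappa,\theta)$ is supercompact and is a target of $\kappa$. We will apply the preceding results with $V_\theta$ as the ground model.

Define $\lambda_i$ for $i<\theta$ as follows. Let $\lambda_0=\kappa$, and let $\lambda_{i+1}$ be the least member of $S$ above $\lambda_i$. At a limit $i$, let $\lambda_i=\eta_i^+$, where $\eta_i=\sup_{k<i}\lambda_k$. Each $\eta_i$ is a strong limit, and it is singular by the choice of $\theta$. By Solovay's theorem on singular cardinals above a supercompact \cite[Theorem 20.8]{jech}, $2^{\eta_i}=\lambda_i$.

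Let $X$ be generic for $A(\kappa)$. Over $V[X]$, iterate the posets $\mathbb L(\lambda_i,\lambda_i,\lambda_{i+1})$ for $i<\theta$, taking inverse limits below $\theta$ and the direct limit at $\theta$. Let $\mathbb C_i$ denote the first $i$ stages. The usual induction shows that $\mathbb C_i$ is countably closed, has size less than $\lambda_{i+1}$, and keeps $\lambda_i$ regular, that $\mathbb C_{i+1}$ is $\lambda_{i+1}$-c.c., and that the rest of the iteration after $\mathbb C_{i+1}$ is $\lambda_{i+1}$-directed-closed. At a limit $i$, the point is that any sequence of ordinals of length less than $\eta_i$ is added by some $\mathbb C_k$ with $k<i$. This keeps $\eta_i^+$ regular and preserves $\eta_i^{\cf(\eta_i)}=\eta_i^+$.

In the extension, therefore, $\theta$ is inaccessible, the regular uncountable cardinals below $\theta$ are the $\lambda_i$, and counting names gives GCH below $\theta$. Let $W^*$ be the $V_\theta$ of the extension.

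Fix $\lambda=\lambda_i$, and put $\delta=\lambda_{i+1}$. If $\mathbb B$ is a complete quotient as in (1), then $|\mathbb B|\leq\delta$ by GCH. So $\mathbb B$ is $\delta$-c.c., and it makes $\lambda$ countable by Lemma~\ref{sat}.

Now let $\mathbb Q\in W^*$ be as in (2), with witness $\mathfrak A$. The extension $W$ of $V_\theta[X]$ by $\mathbb C_{i+1}$ has the form of Section~\ref{setup}, with $\mathbb S=\mathbb C_i$ and $\nu=\lambda$. Choose $k>i$ below $\theta$ so large that the extension $W'$ by $\mathbb C_k$ contains $\mathfrak A$, and hence all of $H_{\delta^+}^{W^*}$. The hypotheses on $\mathbb Q$ then hold in $W'$, and $\mathcal B(\mathbb Q)$ is the same in $W'$ and $W^*$. By Lemma~\ref{sc} and Corollary~\ref{ideal}, $W'$ has a normal, fine, countably complete ideal on $\p_{\omega_1}(\lambda)$ whose quotient is isomorphic to a dense subalgebra of $\mathcal B(\mathbb Q)$. The rest of the iteration adds no $\lambda$-sequences, so the same is true in $W^*$. This proves (2).

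Finally, a complete algebra $\mathbb B$ of size at most $\delta$ is $\delta$-c.c., so $\mathbb B\setminus\{0\}$ is $\delta$-proper. If it makes $\lambda$ countable, the previous paragraph applies to it, and in this case Corollary~\ref{ideal} gives an isomorphism onto $\mathbb B$. This completes the proof of (1).
\end{proof}

\section{Constraints on universality}

The results of this section are theorems of ZFC. They account for the cardinal arithmetic in Theorem~\ref{local} and for the restriction to the critical point $\omega_1$.

\subsection{Cardinal arithmetic}

We begin with the implication postponed from Theorem~\ref{local}. The method of almost disjoint functions is due to Jech and Prikry \cite{jp}.

\begin{proposition}\label{necessary}
Assume CH and $2^{\omega_1}=\lambda^+$. If $I$ is a countably complete ideal on $\omega_1$ and $\mathbb B=\p(\omega_1)/I$ is complete, then $\mathbb B$ makes $\lambda$ countable.
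\end{proposition}

\begin{proof}
Let $G$ be a generic ultrafilter. Since $|\mathbb B|\leq\lambda^+$, Lemma~\ref{basic}(1) shows that $(\lambda^+)^V$ is a cardinal in $V[G]$. Let $L$ be the linear order of functions from $\omega_1^V$ to $\omega_1^V$ in $V$, taken modulo $G$.

In $V$, list the countable subsets of $\omega_1$ in order type $\omega_1$. For $A\subseteq\omega_1$ let $f_A(\alpha)$ be the index of $A\cap\alpha$. If $A\neq B$, then $f_A$ and $f_B$ agree only on a countable set. So $|L|\geq(\lambda^+)^V$.

On the other hand, given $f$, choose in $V$ injections $e_\alpha:f(\alpha)\to\omega$. If $[f']<[f]$, then by genericity and countable completeness there is a unique $n$ with $\{\alpha:e_\alpha(f'(\alpha))=n\}\in G$. This $n$ determines $[f']$. So in $V[G]$ each point of $L$ has countably many predecessors, and $|L|\leq\omega_1^{V[G]}$. Hence $(\lambda^+)^V=\omega_1^{V[G]}$.
\end{proof}

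Without assuming CH, we can still compute $2^{\omega_1}$.

\begin{proposition}\label{arith}
Universality implies $2^{\omega_1}=\omega_2$.
\end{proposition}

\begin{proof}
First take a normal ideal with quotient $\mathcal B(\col(\omega,\omega_1))$. By Lemma~\ref{sat}, the generic ultrapower contains a function $d\in\omega^\omega$ that no member of $V$ eventually dominates. Let $\langle d_\alpha:\alpha<\omega_1\rangle\in V$ represent $d$. If some $f\in V$ eventually dominated every $d_\alpha$, then it would eventually dominate $d$, by \L o\'s's theorem. So $\mathfrak b=\omega_1$.

Now suppose $2^{\omega_1}\geq\omega_3$. Let $\mathbb B$ be the completion of $\col(\omega,\omega_1)$ followed by a finite-support iteration of Hechler forcing of length $\omega_3^V$. It is $\omega_2$-c.c., it has size at most $\omega_3^{\omega_1}=2^{\omega_1}$, and it forces $\mathfrak b>\omega_1$. By Universality and Lemma~\ref{sat}, an extension by $\mathbb B$ has an inner model that contains all its reals and is elementarily equivalent to $V$. This inner model has an unbounded family of size $\omega_1$, which is then unbounded in the whole extension. This is a contradiction.
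\end{proof}

\subsection{Larger critical points}

Let $\kappa=\mu^+$ with $\mu$ regular and uncountable. A saturated normal ideal on $\kappa$ must preserve the stationary subsets of $\mu$, so here one cannot expect all collapsing algebras to occur. It would be natural to ask only for those with a $\mu$-closed dense subset. Even this is impossible, because of the following coding theorem.

\begin{theorem}[L\"ucke \cite{lucke}]\label{coding}
If $\mu=\mu^{<\mu}$ is uncountable, then some $\mu$-closed, $\mu^+$-c.c.\ poset forces that there is a well-ordering of ${}^\mu\mu$ definable with parameters over $H_{\mu^+}$.
\end{theorem}

The poset $\mathbb Q$ in this theorem may be taken to have size at most $2^\mu$. To see this, let $Y\prec H_\chi$ contain $\mathbb Q$, have size $2^\mu$, and be closed under $\mu$-sequences. Then $\mathbb Q\cap Y$ is a $\mu$-closed regular suborder, and all its nice names for subsets of $\mu$ are in $Y$. So the $H_{\mu^+}$ of the smaller extension is an elementary substructure of that of the larger one.

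\begin{proposition}
Suppose $\mu=\mu^{<\mu}$ is uncountable and $\kappa=\mu^+$. Then there is a $\kappa^+$-c.c.\ complete boolean algebra of size at most $2^\kappa$, with a $\mu$-closed dense subset, that collapses $\kappa$ but is not isomorphic to $\p(\kappa)/I$ for any normal ideal $I$.
\end{proposition}

\begin{proof}
Let $\dot{\mathbb Q}$ be a $\col(\mu,\kappa)$-name for a poset of size at most $2^\mu$ as in Theorem~\ref{coding}. Put
\[ \mathbb B_0=\mathcal B(\col(\mu,\kappa)\times\add(\mu,\kappa^+)),\qquad \mathbb B_1=\mathcal B(\col(\mu,\kappa)*\dot{\mathbb Q}). \]
Since $|\col(\mu,\kappa)|=\kappa$, both algebras are $\kappa^+$-c.c.\ and have size at most $2^\kappa$. Both collapse $\kappa$ and have $\mu$-closed dense subsets.

Suppose both are quotients by normal ideals. By Lemma~\ref{sat}, each generic ultrapower computes the $H_{\mu^+}$ of its extension correctly, and the ultrapower maps fix $\mu$. So in both extensions, $H_{\mu^+}$ is elementarily equivalent to $H_{\mu^+}^V$.

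After $\mathbb B_1$, there is a formula $\varphi$ such that $H_{\mu^+}$ satisfies ``for some parameter, $\varphi$ defines a linear order of ${}^\mu\mu$ with no infinite descending sequence.'' After $\mathbb B_0$ this sentence is false. There, any parameter lies in an intermediate model over which the rest of the forcing is a copy of $\add(\mu,\kappa^+)$. By homogeneity, a well-ordering defined from the parameter would put all of ${}^\mu\mu$ into that intermediate model. So at least one of $\mathbb B_0$ and $\mathbb B_1$ is not a quotient.
\end{proof}

All of our models satisfy CH, while Proposition~\ref{arith} leaves room for $2^\omega=\omega_2$.

\begin{question}
Does Universality imply CH? Can it be obtained from the determinacy hypotheses used in \cite{ms}?
\end{question}

\end{document}
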